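\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\p}{\partial}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\begin{document}
\title{On the $C^{1,1}$ regularity of the optimal destabilizing geodesic ray}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
In Donaldson's picture of the space of K\"ahler metrics \cite{Do1,Do2}, an unstable
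K\"ahler class should have a worst direction, in the way that an unstable vector bundle
has a Harder--Narasimhan filtration. Xia \cite{Xia} showed that this direction exists and
is unique. It is a geodesic ray in the metric completion of the space of potentials, and
its construction says only that its points have finite energy. We prove that the ray is
of class $C^{1,1}$, on every compact K\"ahler manifold. The work has three parts.
\begin{enumerate}
\item We estimate the volume forms of the proximal points of the K-energy. These points
follow the optimal ray. The estimate is variational and assumes no smoothness.
\item We bound the real Hessian of a long geodesic segment by a quantity which grows
exponentially with the distance from the initial point and does not depend on the length.
\item We smooth the proximal points at an exponentially small scale, join them to the base
point, and recover the optimal ray in the limit.
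\end{enumerate}

\subsection{The Calabi energy and destabilizing rays}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$. Let $\cH$ be the space of
smooth K\"ahler potentials, $(\cE^2,d_2)$ its completion in the Mabuchi metric, and $K$ the
K-energy. The gradient of $K$ is given by the scalar curvature, and its squared norm is the
Calabi energy $Ca$. Chen \cite[Theorem 1.2]{Ch3} proved that
\begin{equation}\label{eq:chen}
K(u)\ \ge\ K(v)-\sqrt{Ca(v)}\;d_2(u,v),\qquad u,v\in\cH .
\end{equation}
So the Calabi energy of any one metric limits the rate at which $K$ can decrease at
infinity. Donaldson \cite{Do2} obtained the corresponding bound for test configurations.
The best rate is
\begin{equation}\label{eq:kappa}
\kappa=\sup_\ell\Big(-\lim_{t\to\infty}\frac{K(\ell_t)}{t}\Big),
\end{equation}
where $\ell$ runs over the unit speed geodesic rays of $\cE^2$ with $\ell_0=0$. The class
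$[\omega]$ is \emph{geodesically unstable} if $\kappa>0$. In that case Xia \cite{Xia},
building on the weak Calabi flow \cite{St,BDL} and on \cite{DH}, proved that exactly one
ray attains the supremum. We call it the \emph{optimal ray}.

\subsection{On the regularity of the optimal ray}
Geodesic segments between smooth potentials have bounded Laplacian \cite{Ch1}, and in fact
are $C^{1,1}$ \cite{CTW1}. There are similar results for the rays of test configurations
\cite{PS,CTW2}. They do not apply to the optimal ray, which is not given by any algebraic
model. Darvas and Lu \cite{DL} showed that finite energy rays can be approximated, together
with their K-energy slopes, by rays of bounded Laplacian. Their bounds are not uniform along
the approximation, so the regularity of the maximizer in \eqref{eq:kappa} remained open.

\begin{theo}\label{th:main}
Suppose that $[\omega]$ is geodesically unstable, and let $\ell$ be the optimal ray. Then
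$(x,t)\mapsto\ell_t(x)$ is of class $C^{1,1}$ on $X\times[0,T]$ for every $T>0$. There is a
constant $C=C(X,\omega)$ such that
\[
|\dot\ell_t|\le C,\qquad |\nabla^2\ell|\le Ce^{Ct}\qquad\text{on }X\times[0,\infty),
\]
where $\nabla^2$ is the full real Hessian in the variables $(x,t)$.
\end{theo}

The class need not be rational, the automorphism group is arbitrary, and the base point
$\omega$ is any K\"ahler metric in the class. In particular, the direction of steepest
descent $\dot\ell_0$ is a Lipschitz function on $X$. More regularity should not be expected.
Rays of test configurations are in general no better than $C^{1,1}$ \cite{SZ}, and optimal
destabilizers with creases occur already on ruled surfaces \cite{Sz2}.

On a toric manifold, the optimal ray is generated by a convex function on the moment
polytope. Sz\'ekelyhidi \cite{Sz1} studied optimal destabilizing convex functions directly
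on the polytope and proved that they are bounded.

\begin{cor}\label{cor:toric}
On a geodesically unstable toric K\"ahler manifold of any dimension, the convex function
which generates the optimal ray is Lipschitz up to the boundary of the polytope.
\end{cor}

The lower bound of the Calabi energy and the optimal ray are also the subject of the very
recent preprints of Hisamoto \cite{Hi} and Zhang \cite{Zh}; see also Tian--Zhang \cite{TZ}.
We have seen only parts of these preprints and have not been able to compare all of their
statements with ours. Nothing below depends on them, and we claim no priority for the
boundedness of the ray. We do not address whether the ray is algebraic.

\subsection{On the proximal points of the K-energy}
For $\tau>0$ let $\varphi_\tau\in\cE^2$ be the unique minimizer of
\begin{equation}\label{eq:prox}
K_\tau(u)=K(u)+\frac{d_2(0,u)^2}{2\tau}.
\end{equation}
This is one step of Streets' minimizing movement scheme \cite{St}. We let the step
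\emph{grow}. Inequality \eqref{eq:chen}, in its metric form, then forces $\varphi_\tau$ to
stay within distance $o(\tau)$ of $\ell_{\kappa\tau}$. The next theorem needs no instability
assumption.

\begin{theo}\label{th:prox}
There are $p>1$ and $C$, depending only on $(X,\omega)$, such that for all $\tau\ge1$
\[
\|\varphi_\tau\|_{L^\infty}\le C\tau,\qquad
\big\|\omega_{\varphi_\tau}^n/\omega^n\big\|_{L^p}\le e^{C\tau}.
\]
\end{theo}

The model for this theorem is the estimate of Chen and Cheng \cite{CC} for smooth metrics
with bounded scalar curvature and entropy. We take two ideas from their work: to study
$\log(\omega_\varphi^n/\omega^n)-\lambda\varphi$, and to compare with the solution of an
auxiliary Monge--Amp\`ere equation (see also \cite{GPT}). We replace their maximum principle
by a truncation of this function, which yields a competitor in \eqref{eq:prox}. The linear
dependence on $\tau$, in the first bound and in the exponent of the second, is essential.

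\subsection{On the Hessian of long geodesics}
\begin{theo}\label{th:long}
Let $T\ge1$ and $\Lambda\ge1$, and let $u\in\cH$ satisfy
\begin{equation}\label{eq:data}
|u|\le\Lambda T,\qquad \|u\|_{C^4}\le e^{\Lambda T},\qquad
\omega_u\ge e^{-\Lambda T}\omega .
\end{equation}
Then the geodesic $\Phi$ on $X\times[0,T]$ from $0$ to $u$ satisfies
\[
|\dot\Phi|\le\Lambda+1,\qquad |\nabla\Phi|+|\nabla^2\Phi|\le Ce^{Ct},
\]
where $C$ depends only on $(X,\omega)$ and $\Lambda$.
\end{theo}

For the Laplacian along $X$, such a bound is due to Darvas and Lu \cite{DL}, following He
\cite{He}. Weighted Laplacian estimates on long segments were used to construct rays by Chen
\cite[Section 3]{Ch3}. Bounds on the real Hessian were first obtained by Chu, Tosatti and
Weinkove \cite{CTW1,CTW2}. We need independence of $T$, and we obtain it by applying the
maximum principle to the $(2,0)$ part of the Hessian.

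\medskip\noindent{\bf Organization:} Section 2 collects the known results that we use.
Theorem \ref{th:prox} is proved in Section 3 and Theorem \ref{th:long} in Section 4. These
two sections are independent. Section 5 proves Theorem \ref{th:main} and Corollary
\ref{cor:toric}.

\section{Brief review of finite energy potentials}
Unless we say otherwise, $C$ denotes a constant depending only on $(X,\omega)$, which may
change from line to line.

\subsection{The functionals}
Put $\omega_u=\omega+\ddb u$, $V=\int_X\omega^n$, $dV=\omega^n/V$ and
$\MA(u)=\omega_u^n/V$. We write $\cE\supset\cE^1\supset\cE^2$ for the classes of
$\omega$-psh functions of full mass and of finite energy \cite{GZ}. For $u\in\cE^1$ and a
smooth closed real $(1,1)$-form $\theta$, set
\[
E(u)=\frac1{(n+1)V}\sum_{j=0}^n\int_Xu\,\omega_u^j\wedge\omega^{n-j},\qquad
E_\theta(u)=\frac1{nV}\sum_{j=0}^{n-1}\int_Xu\,\theta\wedge\omega_u^j\wedge\omega^{n-1-j}.
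\]
The functional $E$ is nondecreasing, and so is $E_\theta$ when $\theta\ge0$. By concavity,
\begin{equation}\label{eq:concave}
E(v)-E(u)\le\int_X(v-u)\MA(u).
\end{equation}
For a probability measure $\mu=f\,dV$ let $\Ent(\mu)=\int f\log f\,dV\ge0$, and let
$\Ent(\mu)=+\infty$ if $\mu$ has no density. With $\underline R$ the average scalar curvature,
\begin{equation}\label{eq:K}
K(u)=\Ent(\MA(u))+\underline R\,E(u)-nE_{\Ric(\omega)}(u).
\end{equation}

\subsection{The metric structure}
The following facts are proved in \cite{Da1,Da2,BDL}; the convexity of $K$ rests on \cite{BB}.
\begin{enumerate}
\item The space $(\cE^2,d_2)$ is complete and CAT(0), and $\cH$ is dense in it. The
functional $K$ is lower semicontinuous and convex along its geodesics.
\item The metric $d_1$ of $\cE^1$ satisfies $d_1\le d_2$ and $d_1(u,v)\le C\sup|u-v|$. If
$u\le v$, then $d_1(u,v)=E(v)-E(u)$. If $u_t,v_t$ $(0\le t\le T)$ are geodesics with
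$u_0=v_0$, then
\begin{equation}\label{eq:d1}
d_1(u_t,v_t)\le\frac tT\,d_1(u_T,v_T).
\end{equation}
\item If $u\le v\le w$ in $\cE^2$, then $d_2(v,w)\le d_2(u,w)$.
\item For $u\in\cE^1$,
\begin{equation}\label{eq:linear}
|\sup u|+|E(u)|+|E_{\Ric(\omega)}(u)|\le C(1+d_1(0,u)).
\end{equation}
\end{enumerate}
By the first fact, $K_\tau$ has a unique minimizer $\varphi_\tau$, and (see \cite{Ba})
\begin{equation}\label{eq:strong}
K_\tau(u)\ge K_\tau(\varphi_\tau)+\frac{d_2(u,\varphi_\tau)^2}{2\tau},\qquad u\in\cE^2 .
\end{equation}
Let $|\p K|(v)$ be the metric slope of $K$ at a point where $K(v)<\infty$. Convexity gives
the metric form of \eqref{eq:chen}:
\begin{equation}\label{eq:slope}
K(u)\ge K(v)-|\p K|(v)\,d_2(u,v),\qquad u\in\cE^2 .
\end{equation}

\begin{theo}[Xia \cite{Xia}]\label{th:xia}
If $\kappa>0$, then $\inf_{\cE^2}|\p K|=\kappa$, and a unique unit speed ray attains the
supremum in \eqref{eq:kappa}.
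\end{theo}

\subsection{Monge--Amp\`ere equations}
There is $\alpha>0$ such that $\int e^{-\alpha\psi}dV\le C$ for all $\omega$-psh $\psi$ with
$\sup\psi=0$. By Jensen's inequality, for these $\psi$ and every probability measure $\sigma$,
\begin{equation}\label{eq:alpha}
\int_X(-\psi)\,d\sigma\le C(1+\Ent(\sigma)).
\end{equation}
Every probability measure $f\,dV$ equals $\MA(\psi)$ for some $\psi\in\cE$ \cite{GZ}. If
$f\in L^q$ with $q>1$, then $\osc\psi$ is bounded in terms of $q$ and $\|f\|_q$ \cite{Ko}.
If $\lambda>0$ and $g\ge0$ is bounded with $\int g\,dV>0$, then $\MA(v)=e^{\lambda v}g\,dV$
has a bounded $\omega$-psh solution \cite{EGZ}.

We use the domination principle in the following form, as Guedj and Lu do in \cite{GL}.

\begin{lem}\label{lem:dom}
Let $u,v\in\cE$ and $0\le c<1$. If $\MA(u)\le c\MA(v)$ on $\{u<v\}$, then $u\ge v$.
\end{lem}
\begin{proof}
The comparison principle gives $\int_{\{u<v\}}\MA(v)\le\int_{\{u<v\}}\MA(u)$. So both
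integrals vanish, and the usual domination principle \cite[Chapter 10]{GZ} applies.
\end{proof}

The constant in Ko\l odziej's estimate grows only logarithmically with the density.

\begin{lem}\label{lem:log}
Let $p>1$ and $N\ge1$. If $u\in\cE$ and $\MA(u)=f\,dV$ with $\|f\|_p\le e^N$, then
$\osc u\le C_pN$.
\end{lem}
\begin{proof}
Normalize $\sup u=0$. Put $q=(1+p)/2$ and $U=\{u<-s\}$. Since $dV(U)\le Ce^{-\alpha s}$,
H\"older's inequality shows that $g=2\cdot 1_Uf$ has $\|g\|_1\le\|g\|_q\le1$ when $s=C_pN$.
Solve $\MA(h)=(g+1-\|g\|_1)\,dV$ with $\sup h=0$. Then $h\ge-C_p$. On $\{u<h-s\}\subset U$
we have $\MA(u)\le\frac12\MA(h)$, so $u\ge h-s$ by Lemma \ref{lem:dom}.
\end{proof}

\section{On the proximal points of the K-energy}
\subsection{The proximal points follow the optimal ray}
\begin{prop}\label{prop:follow}
If $\kappa>0$ and $\ell$ is the optimal ray, then
$d_2(\varphi_\tau,\ell_{\kappa\tau})=o(\tau)$ as $\tau\to\infty$.
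\end{prop}
\begin{proof}
Given $\epsilon>0$, Theorem \ref{th:xia} provides $v$ with $|\p K|(v)\le\kappa+\epsilon$. By
\eqref{eq:slope}, $K(u)\ge-(\kappa+\epsilon)d_2(0,u)-C_\epsilon$ for all $u$. Hence
\[
K_\tau(\varphi_\tau)\ge-\tfrac12(\kappa+\epsilon)^2\tau-C_\epsilon .
\]
On the other hand, $K_\tau(\ell_{\kappa\tau})=-\frac12\kappa^2\tau+o(\tau)$. Apply
\eqref{eq:strong} with $u=\ell_{\kappa\tau}$, and let $\epsilon\to0$.
\end{proof}

\subsection{Setup of the estimate}
In the rest of this section $\kappa$ is arbitrary and $\tau\ge1$. We have
$K_\tau(\varphi_\tau)\le K_\tau(0)=0$, while $K\ge-C(1+d_2(0,\cdot))$ by \eqref{eq:K} and
\eqref{eq:linear}. It follows that
\begin{equation}\label{eq:basic}
d_2(0,\varphi_\tau)+|\sup\varphi_\tau|+\Ent(\MA(\varphi_\tau))\le C\tau .
\end{equation}
Put $\varphi=\varphi_\tau-\sup\varphi_\tau\le0$ and $\mu=\MA(\varphi)=f\,dV$. We need only
the following one-sided consequence of minimality.

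\begin{lem}\label{lem:oneside}
Let $v\in\cE^2$ satisfy $\varphi\le v\le A\tau$, where $A\ge0$. Then
\[
K(v)-K(\varphi)\ge-(A+C)\big(E(v)-E(\varphi)\big).
\]
\end{lem}
\begin{proof}
For a constant $M$ and $u\in\cE^2$,
\begin{equation}\label{eq:shift}
d_2(M,u)^2=d_2(0,u)^2-2M\,E(u)+M^2 .
\end{equation}
Indeed, let $u\in\cH$ and let $u_t$ $(0\le t\le1)$ be the geodesic from $0$ to $u$. Then
$d_2(0,u)^2=\int\dot u_0^2\,dV$ and $E(u)=\int\dot u_0\,dV$ by \cite{Ch1}, and the geodesic
from $M$ to $u$ is $u_t+(1-t)M$. This proves \eqref{eq:shift} on $\cH$, and the general case
follows by density.

Put $v'=v+\sup\varphi_\tau$ and $M=(A+C)\tau$, so that $\varphi_\tau\le v'\le M$. Then
$d_2(M,v')\le d_2(M,\varphi_\tau)$, and \eqref{eq:shift} gives
\[
d_2(0,v')^2-d_2(0,\varphi_\tau)^2\le2M\big(E(v)-E(\varphi)\big).
\]
Now use $K_\tau(v')\ge K_\tau(\varphi_\tau)$ and the invariance of $K$ under adding constants.
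\end{proof}

Fix $\lambda\ge1$ with $\chi:=\Ric(\omega)+\lambda\omega\ge0$. For $u\in\cE^1$ of finite
entropy, define $G_u:X\to[-\infty,\infty)$ almost everywhere by
\[
\MA(u)=e^{\lambda u+G_u}\,dV .
\]
Since $nE_\omega(u)=(n+1)E(u)-\int u\MA(u)$, formula \eqref{eq:K} becomes
\begin{equation}\label{eq:KG}
K(u)=\int_XG_u\MA(u)+\big(\underline R+(n+1)\lambda\big)E(u)-nE_\chi(u).
\end{equation}
Write $G=G_\varphi=\log f-\lambda\varphi\ge\log f$. By \eqref{eq:alpha} and \eqref{eq:basic},
\begin{equation}\label{eq:Gplus}
\int_XG_+\,d\mu\le C\tau .
\end{equation}

\subsection{The truncation inequality}
For $s>0$ put
\[
a(s)=\mu\{G>s\},\qquad H(s)=\int_X(G-s)_+\,d\mu .
\]

\begin{prop}\label{prop:trunc}
There are $C_1,C_2$, depending only on $(X,\omega)$, such that
\[
H(s)\le C_2\,a(s)\big(1+s\,a(s)^{1/n}\big)\qquad\text{for all }s\ge C_1\tau .
\]
\end{prop}
\begin{proof}
Put $\nu=e^{-(G-s)_+}\mu\le\mu$ and $m=1-\nu(X)$. By \eqref{eq:Gplus},
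\begin{equation}\label{eq:m}
m\le a(s)\le C\tau/s .
\end{equation}
If $m=0$, then $H(s)=0$. So assume $0<m\le2^{-n-1}$ and $s\ge\tau$. The constant $C_1$ is
chosen at the end, and no other constant depends on it.

\medskip\noindent\emph{Step 1: the competitor.} Let $v$ be the bounded solution of
\[
\MA(v)=e^{\lambda v+\min(G,s)}\,dV .
\]
Put $w=v-\varphi$ and $\mu'=\MA(v)$, so that $\mu'=e^{\lambda w}\nu$. For $\epsilon>0$ we have
$\mu'\le e^{-\lambda\epsilon}\mu$ on $\{v<\varphi-\epsilon\}$. So $w\ge0$ by Lemma
\ref{lem:dom}. Moreover,
\begin{equation}\label{eq:wnu}
\int_Xw\,d\nu\le\int_X(e^{\lambda w}-1)\,d\nu=m .
\end{equation}
Since $v\le w$ and $\nu\le\mu$, inequalities \eqref{eq:alpha} and \eqref{eq:basic} give
\[
\nu(X)\sup v\le\int_Xw\,d\nu+\int_X(\sup v-v)\,d\mu\le C\tau .
\]
Thus $0\le\sup v\le C\tau$. The density of $\mu'$ is then at most $e^{Cs}$, and Lemma
\ref{lem:log} gives
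\begin{equation}\label{eq:vbound}
\|v\|_\infty\le Cs .
\end{equation}

\medskip\noindent\emph{Step 2: comparison of the energies.} We have $G_v=\min(G,s)$. On
$\{G<s\}$ we have $\nu=\mu$, and hence $\mu'\ge\mu$. As $\mu$ and $\mu'$ have the same mass,
\[
\int_XG_v\,d\mu'-\int_XG\,d\mu=-\int_X(s-G)_+\,d(\mu'-\mu)-H(s)\le-H(s).
\]
Since $E_\chi(v)\ge E_\chi(\varphi)$, formula \eqref{eq:KG} gives
\[
K(v)-K(\varphi)\le-H(s)+C\big(E(v)-E(\varphi)\big).
\]
Combining this with Lemma \ref{lem:oneside}, \eqref{eq:concave} and \eqref{eq:wnu}, we get
\begin{equation}\label{eq:H1}
H(s)\le C\int_Xw\,d\mu\le Cm+C\int_Xw\,d(\mu-\nu).
\end{equation}

\medskip\noindent\emph{Step 3: the auxiliary equation.} The probability measure
$\sigma=(\mu-\nu)/m$ has density at most $f/m\le e^G/m$. Therefore
\[
\Ent(\sigma)\le\int_XG\,d\sigma+\log\frac1m\le s+\frac{H(s)}m+\log\frac1m .
\]
Solve $\MA(\psi)=\sigma$ with $\psi\in\cE$ and $\sup\psi=0$. Put $\delta=(2m)^{1/n}\le\frac12$
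and
\[
h=(1-\delta)v+\delta\big(\psi-\|v\|_\infty\big)-(n+1).
\]
Then $h\le v-(n+1)$. So $w>n+1$ on $\{\varphi<h\}$, and on this set
\[
\MA(h)\ge(1-\delta)^ne^{\lambda w}\nu+\delta^n\sigma\ge2\nu+2(\mu-\nu)=2\mu .
\]
By Lemma \ref{lem:dom}, $\varphi\ge h$. With \eqref{eq:vbound}, this gives
\[
w\le n+1+\delta\,(Cs-\psi).
\]
Integrate against $\mu-\nu=m\sigma$, and use \eqref{eq:alpha} and the boundedness of
$\delta\log(1/m)$. Then \eqref{eq:H1} becomes
\[
H(s)\le Cm+Cm\delta s+C\delta H(s).
\]
By \eqref{eq:m} we can choose $C_1\ge1$ so that $s\ge C_1\tau$ implies both $m\le2^{-n-1}$
and $C\delta\le\frac12$. The last term is then absorbed, since $H(s)$ is finite. Finally
$m\le a(s)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:prox}}
Define
\[
s_0=C_1\tau,\qquad s_{k+1}=s_k+2C_2\big(1+2^{-k/n}s_k\big).
\]
We claim that $a(s_k)\le2^{-k}$. This is clear for $k=0$. If it holds for $k$, then
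Proposition \ref{prop:trunc} gives
\[
a(s_{k+1})\le\frac{H(s_k)}{s_{k+1}-s_k}\le2^{-k-1}.
\]
The product $\prod_k(1+2C_22^{-k/n})$ converges, so $s_k\le C_3(\tau+k)$. With
$\gamma=(\log2)/(2C_3)$ we obtain
\[
\int_Xf^{1+\gamma}\,dV\le\int_Xe^{\gamma G}\,d\mu
\le e^{\gamma s_0}+\sum_{k\ge0}2^{-k}e^{\gamma s_{k+1}}\le e^{C\tau}.
\]
This is the second estimate, with $p=1+\gamma$. The first follows from Lemma \ref{lem:log}
and \eqref{eq:basic}. \qed

\section{On the Hessian of long geodesics}
In this section we prove Theorem \ref{th:long}. Constants may depend on $\Lambda$, but not on
$T$, on $u$, or on the parameter $\epsilon$ below. The phrase ``for small $\epsilon$'' allows
the threshold to depend on $T$ and $u$.

\subsection{Setup of the problem}
On $X\times[0,T]\times S^1$, with $z=t+\sqrt{-1}\,\theta$, use the product metric
$\hat\omega=\omega+\sqrt{-1}\,dz\wedge d\bar z$. By \cite{Ch1}, for each $\epsilon>0$ the problem
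\begin{equation}\label{eq:eps}
\Omega:=\omega+\ddb\Phi>0,\qquad\Omega^{n+1}=\epsilon\,\hat\omega^{n+1},\qquad
\Phi|_{t=0}=0,\quad\Phi|_{t=T}=u
\end{equation}
has a smooth $S^1$-invariant solution. As $\epsilon\to0$, the solutions converge uniformly to
the geodesic. So it suffices to prove the estimates for \eqref{eq:eps} with $\epsilon$ small.

Put $\Lambda'=\Lambda+1$ and $\epsilon'=\epsilon\max(\omega^n/\omega_u^n)$. For small
$\epsilon$, the functions
\[
-\Lambda't+2\epsilon t^2\qquad\text{and}\qquad u-\Lambda'(T-t)+2\epsilon'(T-t)^2
\]
are subsolutions lying below $\Phi$ on the boundary. They agree with $\Phi$ at $t=0$ and at
$t=T$ respectively. As $\Phi$ is convex in $t$, the comparison principle gives
\begin{equation}\label{eq:C0}
|\dot\Phi|\le\Lambda',\qquad|\Phi|\le\Lambda't .
\end{equation}

We use covariant derivatives of $\hat\omega$ and an $\omega$-unitary frame $e_1,\dots,e_n$ of
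$X$. The indices $j,k,l$ are tangent to $X$, while $a,b$ run over all $n+1$ directions. Let
$\Delta_\Omega=\Omega^{a\bar b}\nabla_a\nabla_{\bar b}$, and put
\[
S=\sum_k\Omega_{k\bar k},\quad\cP=\tr_\Omega\omega,\quad\cR=\Omega^{z\bar z},\quad
N=|\p_X\Phi|_\omega,\quad\cT=\sum_k|\nabla_k\Omega|^2_\Omega .
\]
Then $\Delta_\Omega\Phi=n+1-\cP$, and $\Delta_\Omega h=\frac14h''\cR$ for a function $h(t)$.
By the inequality of the means,
\begin{equation}\label{eq:amgm}
\cP+\eta\cR\ge(n+1)(\eta/\epsilon)^{1/(n+1)},\qquad\eta>0 .
\end{equation}

Let $\mathsf A=(\Omega_{j\bar k})$ be the $X$-block of $\Omega$, and write the mixed column
$(\Omega_{j\bar z})$ as $\mathsf A\xi$. The $X$-block of $\Omega^{-1}$ is
$\mathsf A^{-1}+\cR\xi\xi^*$, and its mixed column is $-\cR\xi$. Consequently
\begin{equation}\label{eq:block}
\cP S\ge n^2,\qquad|\Omega^{z\bar k}|\,|\Omega_{j\bar z}|\le\cR S|\xi|^2\le\cP S .
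\end{equation}

\subsection{The differential inequalities}
Differentiating \eqref{eq:eps} gives $\Omega^{a\bar b}\nabla_k\Omega_{a\bar b}=0$.
Differentiating once more gives
\begin{equation}\label{eq:twice}
\Omega^{a\bar b}\nabla_{\bar k}\nabla_k\Omega_{a\bar b}=|\nabla_k\Omega|_\Omega^2,\qquad
\big|\Omega^{a\bar b}\nabla_k\nabla_j\Omega_{a\bar b}\big|
\le|\nabla_j\Omega|_\Omega|\nabla_k\Omega|_\Omega .
\end{equation}
Note that $\nabla_a\Omega_{j\bar b}=\nabla_j\Omega_{a\bar b}$, and that the curvature of
$\hat\omega$ vanishes unless all its indices are tangent to $X$. The calculation of Aubin and
Yau \cite{Yau}, with \eqref{eq:block}, then gives
\begin{equation}\label{eq:S}
\Delta_\Omega S\ge\cT-C_0\cP S,\qquad|\p S|_\Omega^2\le S\cT .
\end{equation}
For the second inequality, write $\p_aS=\sum_k\nabla_k\Omega_{a\bar k}$ and use
$\sum_k|e_k|^2_\Omega=S$. The same calculation in the flat direction shows that
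$D=\Omega_{z\bar z}=\frac14\ddot\Phi$ satisfies
\begin{equation}\label{eq:D}
\Delta_\Omega\log D\ge0 .
\end{equation}

Now let $B=(\nabla_k\nabla_j\Phi)$ be the $(2,0)$ part of the Hessian along $X$. Put
$\beta=|B|_\omega$ and $W=\beta+3S$.

\begin{lem}\label{lem:W}
There are $C_4,C_5$, depending only on $(X,\omega)$, such that wherever $W\ge C_5(1+S)$,
\[
\Delta_\Omega\log W\ge-C_4\cP-\frac{C_5}{W}\Big((1+N^2)\cP+(1+S)\,|\p\log W|^2_\Omega\Big).
\]
\end{lem}
\begin{proof}
Write $\nabla'B$ and $\nabla''B$ for the $(1,0)$ and $(0,1)$ derivatives of $B$. In their
norms, the derivative index is measured with $\Omega$ and the other indices with $\omega$.
Commuting derivatives, we have
\begin{equation}\label{eq:dbarB}
\nabla_{\bar b}B_{jk}=\nabla_k\Omega_{j\bar b}+R_{k\bar bj}{}^l\,\Phi_l .
\end{equation}
Put $Z=(S\cT)^{1/2}+N\cP^{1/2}$. By \eqref{eq:dbarB} and \eqref{eq:S},
\begin{equation}\label{eq:Z}
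|\nabla''B|\le CZ,\qquad|\p S|_\Omega\le Z .
\end{equation}
Apply $\Omega^{a\bar b}\nabla_a$ to \eqref{eq:dbarB}. The first term gives
$\Omega^{a\bar b}\nabla_k\nabla_j\Omega_{a\bar b}$, whose norm is at most $\cT$ by
\eqref{eq:twice}. The second gives
\[
\Omega^{a\bar b}(\nabla_aR_{k\bar bj}{}^l)\,\Phi_l
+\Omega^{a\bar b}R_{k\bar bj}{}^l\,\nabla_a\nabla_l\Phi .
\]
The terms with $a$ tangent to $X$ are $O(\cP(N+\beta))$. For $a=z$, the $S^1$-invariance gives
$\nabla_z\nabla_l\Phi=\Omega_{l\bar z}$, so that term is $O(\cP S)$ by \eqref{eq:block}. Hence
\[
|\Delta_\Omega B|\le\cT+C\cP(\beta+S+N).
\]

Take $C_5\ge6$, so that $\beta\ge W/2>0$ at the points in question. The Bochner formula gives
\[
\Delta_\Omega\beta^2\ge|\nabla'B|^2+|\nabla''B|^2-2\beta|\Delta_\Omega B|-C\cP\beta^2 .
\]
Since $2|\p\beta|_\Omega\le|\nabla'B|+|\nabla''B|$, we have
$|\nabla'B|^2\ge4|\p\beta|_\Omega^2-4|\p\beta|_\Omega|\nabla''B|$. Therefore
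\[
\Delta_\Omega\beta\ge-\cT-C\cP(\beta+S+N)
+\frac{|\p\beta|_\Omega^2-2|\p\beta|_\Omega|\nabla''B|}{\beta}.
\]
Put $Y=|\p\log W|_\Omega$. By \eqref{eq:Z}, $|\p\beta|_\Omega$ differs from $WY$ by at most
$3Z$. As $W/2\le\beta\le W$, the last fraction is at least $WY^2-CYZ-CZ^2/W$. Adding three
times the first inequality in \eqref{eq:S}, we find
\[
W\Delta_\Omega\log W=\Delta_\Omega W-WY^2\ge2\cT-C\cP(W+N)-CYZ-CZ^2/W .
\]
Finally, $CYZ\le\cT+C'(1+S)Y^2+N^2\cP$. Also $CZ^2/W\le\cT+N^2\cP$ if $C_5$ is large. The
terms in $\cT$ cancel, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:long}}
\emph{Step 1: the Laplacian along $X$.} For a constant $\vartheta$, consider
\[
Q=\log S-(C_0+1)\Phi-\vartheta t+4e^{-t}.
\]
By \eqref{eq:S} and \eqref{eq:amgm}, $\Delta_\Omega Q\ge\cP+e^{-t}\cR-C>0$ for small
$\epsilon$. So $Q$ is largest on the boundary. By \eqref{eq:data}, it is at most $C$ there if
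$\vartheta=\vartheta(X,\omega,\Lambda)$ is large. Now \eqref{eq:C0} bounds $S$, and the elliptic
gradient estimate on each slice $X\times\{t\}$ bounds $N$:
\begin{equation}\label{eq:SN}
S+N\le Ce^{Ct}.
\end{equation}

\medskip\noindent\emph{Step 2: the real Hessian along $X$.} Put $A=C_4+2$ and, for a new
constant $\vartheta\ge1$,
\[
Q=\log W-A\Phi-\vartheta t+4e^{-t}.
\]
Suppose that $Q$ attains its maximum at an interior point. There $\p Q=0$, so by \eqref{eq:C0}
\[
|\p\log W|^2_\Omega\le C\big(N^2\cP+\vartheta^2\cR\big).
\]
By Lemma \ref{lem:W} and \eqref{eq:SN}, there is $C_6$, independent of $\vartheta$, with the
following property. If $W\ge C_6\vartheta^2e^{C_6t}$ at this point, then
\[
\Delta_\Omega\log W\ge-(C_4+1)\cP-\tfrac12e^{-t}\cR .
\]
In that case $\Delta_\Omega Q\ge\cP+\frac12e^{-t}\cR-A(n+1)$, which is positive for small
$\epsilon$. This is impossible at a maximum. So $W<C_6\vartheta^2e^{C_6t}$ at an interior
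maximum.

Now fix $\vartheta\ge C_6+A\Lambda'$, large enough that $Q\le C$ at $t=T$. Then $Q\le C$ at
its maximum, whether this is interior or on the boundary. Hence
\begin{equation}\label{eq:Wbound}
W\le Ce^{Ct}.
\end{equation}

\medskip\noindent\emph{Step 3: the boundary.} We use the barrier method of \cite{Gu,Ch1} and
keep track of the constants. Fix one of the two ends. Let $u'\in\{0,u\}$ be the boundary value
there, let $\omega'=\omega_{u'}$, and let $r\in[0,1]$ be the distance in $t$ from that end. Put
\[
\Psi=\Phi-u',\qquad q=|\p_X\Psi|_{\omega'},\qquad q_1=\max_{r\le1}q,\qquad
\cP'=\tr_\Omega\omega' .
\]
Then $|\Psi|\le\Lambda'r$. With the connection of $\omega'$, equation \eqref{eq:eps} gives
$\Delta_\Omega(\p_X\Psi)=\p_X\log(\omega^n/\omega'^n)$. By the Bochner formula and the Kato
inequality,
\[
\Delta_\Omega q\ge-\Gamma\cP'q-\Gamma'\qquad\text{where }q>0 .
\]
Here $\Gamma$ is a dimensional multiple of the supremum of the curvature of $\omega'$, and
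$\Gamma'$ is independent of $\epsilon$. Set
\[
c_1=\Gamma q_1+1,\qquad c_2=q_1+c_1(\Lambda'+1),\qquad h=q+c_1(r^2-\Psi)-c_2r .
\]
We have $h\le0$ where $r=0$, where $r=1$, and where $q=0$. At all other points,
\[
\Delta_\Omega h\ge\cP'+\tfrac12\cR-\Gamma'-c_1(n+1),
\]
and this is positive for small $\epsilon$ by \eqref{eq:amgm}. So $h\le0$. Dividing by $r$ and
letting $r\to0$, we get $|\p_X\dot\Phi|_{\omega'}\le c_2+c_1\Lambda'$ at the end in question.
There, equation \eqref{eq:eps} reads
\[
D=\tfrac14|\p_X\dot\Phi|_{\omega'}^2+\epsilon\,\omega^n/\omega'^n .
\]
By \eqref{eq:data} and \eqref{eq:SN}, both $\Gamma$ and $q_1$ are at most $C$ at the end $t=0$,
and at most $e^{CT}$ at the end $t=T$. So the same bounds hold for $D$.

\medskip\noindent\emph{Step 4: the derivatives in $t$.} By Step 3 and \eqref{eq:D}, the
maximum principle gives $\log D\le C+Ct$. Since $\Omega>0$,
\[
\tfrac14|\p_X\dot\Phi|^2_\omega=\sum_k|\Omega_{k\bar z}|^2\le SD\le Ce^{Ct}.
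\]
Together with \eqref{eq:SN} and \eqref{eq:Wbound}, this bounds all first and second
derivatives of $\Phi$. Let $\epsilon\to0$. \qed

\section{On the regularity of the optimal ray}
\subsection{Smoothing at an exponentially small scale}
\begin{prop}\label{prop:smooth}
For each $\tau\ge2$ there is $u_\tau\in\cH$ with
\[
d_1(u_\tau,\varphi_\tau)\le C,\qquad|u_\tau|\le C\tau,\qquad
\|u_\tau\|_{C^4}\le e^{C\tau},\qquad\omega_{u_\tau}\ge\frac{\omega}{2\tau}.
\]
\end{prop}
\begin{proof}
Fix finitely many coordinate balls $V_i\Subset U_i\Subset U_i'$ such that the $V_i$ cover $X$.
Write $\omega=\ddb\rho_i$ on $U_i'$. Let $\eta_r$ be a standard radial mollifier. For an
$\omega$-psh function $h$ and small $r$, put
\[
h_{i,r}=(h+\rho_i)*\eta_r-\rho_i\qquad\text{near }\overline{U_i}.
\]
This function is smooth and $\omega$-psh, and $h_{i,r}\ge h$.

\medskip\noindent\emph{Step 1: a smooth majorant.} Let $\zeta_i$ be a partition of unity
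subordinate to the $U_i$, and put $g=\sum\zeta_i(\varphi_\tau)_{i,r}\ge\varphi_\tau$. By
Theorem \ref{th:prox},
\[
|g|\le C\tau,\qquad\|g\|_{C^2}\le C\tau r^{-2},\qquad
\int_X(g-\varphi_\tau)\,dV\le C\tau r^2 .
\]
For the last inequality, move the convolution onto the smooth form $\zeta_i\,dV$. If $p'$ is
the exponent conjugate to $p$, it follows that $\|g-\varphi_\tau\|_{p'}\le C\tau r^{2/p'}$. By
the $L^p$ bound of Theorem \ref{th:prox}, we may take $r=e^{-C\tau}$ so that
$\int(g-\varphi_\tau)\MA(\varphi_\tau)\le1$.

\medskip\noindent\emph{Step 2: a Lipschitz potential.} Let $h$ be the largest $\omega$-psh
function below $g$. Then $\varphi_\tau\le h\le g$, so by \eqref{eq:concave}
\[
d_1(h,\varphi_\tau)=E(h)-E(\varphi_\tau)\le1 .
\]
By Berman \cite{Be}, $h$ is the uniform limit as $b\to\infty$ of the smooth solutions $h_b$ of
$\MA(h_b)=e^{b(h_b-g)}dV$. We repeat his Laplacian estimate to record the constants. Put
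$S_b=n+\Delta h_b$. With $C_7=C_7(X,\omega)$, the Aubin--Yau inequality gives
\[
\Delta_{\omega_{h_b}}\big(\log S_b-C_7h_b\big)\ge b\Big(1-\frac{n+\Delta g}{S_b}\Big)-nC_7 .
\]
If $b\ge2nC_7$, then $S_b\le2\sup(n+\Delta g)$ at a maximum of $\log S_b-C_7h_b$. Therefore
\[
S_b\le2\sup(n+\Delta g)\,e^{C_7\osc h_b}\le e^{C\tau}
\]
for large $b$. By the elliptic gradient estimate, $h$ is Lipschitz with constant at most
$e^{C\tau}$.

\medskip\noindent\emph{Step 3: Richberg's gluing.} Choose smooth functions
$\chi_i:U_i'\to[-1,0]$ which equal $0$ on $V_i$ and $-1$ near $\p U_i$. Choose $0<c\le1$ with
$c\,\ddb\chi_i\ge-\omega/2$ on $U_i$. Put $\delta=1/\tau$. By Step 2, we can take
$r'=e^{-C\tau}$ so that $|h_{i,r'}-h|\le c\delta/10$ on $\overline{U_i}$. The functions
\[
v_i=(1-\delta)h_{i,r'}+c\delta\chi_i
\]
satisfy $\omega+\ddb v_i\ge\delta\omega/2$ and have $C^4$ norm at most $e^{C\tau}$. Near a
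point of $\p U_i$ which lies in $V_j$, we have $v_i\le v_j-\frac9{10}c\delta$.

Let $u_\tau(x)$ be the regularized maximum, with parameter $c\delta/10$, of the $v_i(x)$ for
which $x\in U_i$; see \cite[I.5.18]{De}. Then $u_\tau$ is smooth on $X$ and
$\omega_{u_\tau}\ge\delta\omega/2$. The derivatives of order at most four of the regularized
maximum are bounded by powers of $\tau$, so $\|u_\tau\|_{C^4}\le e^{C\tau}$. Finally,
$|u_\tau-h|\le\delta\|h\|_\infty+C\le C$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Let $\tau$ be large and put $T=\kappa\tau$. The potential $u_\tau$ of Proposition
\ref{prop:smooth} satisfies \eqref{eq:data} with $\Lambda$ independent of $\tau$. Let
$\Phi^\tau$ be the geodesic on $[0,T]$ from $0$ to $u_\tau$. By Theorem \ref{th:long},
\begin{equation}\label{eq:uniform}
|\dot\Phi^\tau|\le C,\qquad|\nabla\Phi^\tau|+|\nabla^2\Phi^\tau|\le Ce^{Ct},
\end{equation}
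uniformly in $\tau$. For fixed $t$, inequality \eqref{eq:d1} and Propositions
\ref{prop:follow} and \ref{prop:smooth} give
\[
d_1(\Phi^\tau_t,\ell_t)\le\frac t{\kappa\tau}
\Big(d_1(u_\tau,\varphi_\tau)+d_2(\varphi_\tau,\ell_{\kappa\tau})\Big)\longrightarrow0
\qquad(\tau\to\infty).
\]
By \eqref{eq:uniform}, a subsequence of $\Phi^\tau$ converges in $C^1$ on compact subsets of
$X\times[0,\infty)$, and the limit satisfies the same bounds. Uniform convergence implies
convergence in $d_1$, so the limit is $\ell$. \qed

\subsection{Proof of Corollary \ref{cor:toric}}
Let $\omega$ be torus invariant, with moment polytope
\[
P=\{x:\ l_j(x)=\langle m_j,x\rangle+c_j\ge0\text{ for all }j\}.
\]
On the open orbit write $\omega=\ddb\psi_0(\xi)$, where $\xi_i=\log|z_i|^2$. By \cite{Gui},
the Legendre transform $\psi_0^*$ differs from $\sum l_j\log l_j$ by a smooth function on $P$.
By uniqueness, the optimal ray is torus invariant. Put $\psi_t=\psi_0+\ell_t$. Invariant
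geodesics become affine under the Legendre transform, so
\[
\psi_t^*=\psi_0^*+tF
\]
for a convex function $F$ on the interior of $P$. This is the generating function. By Theorem
\ref{th:main}, $F$ is bounded, $\psi_1$ is locally $C^{1,1}$, and $D^2\psi_1\le C\,D^2\psi_0$.

For $i=0,1$, the function $s\mapsto l_j(\nabla\psi_i(\xi+sm_j))$ has derivative
$D^2\psi_i(m_j,m_j)$. It tends to $\min_Pl_j=0$ as $s\to-\infty$, because $\psi_1-\psi_0$ is
bounded. Integrating in $s$ gives
\[
l_j(\nabla\psi_1(\xi))\le C\,l_j(\nabla\psi_0(\xi)).
\]
Let $x$ be an interior point at which $F$ is differentiable. Put $\xi=\nabla\psi_1^*(x)$ and
$y=\nabla\psi_0(\xi)$, so that $x=\nabla\psi_1(\xi)$. Then
\[
\nabla F(x)=\nabla\psi_0^*(y)-\nabla\psi_0^*(x)=\sum_ja_jm_j+O(1),\qquad
a_j=\log\frac{l_j(y)}{l_j(x)}\ge-C .
\]
Fix an interior point $x_0$. Since $F$ is convex and bounded,
$\langle\nabla F(x),x_0-x\rangle\le C$. Hence
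\[
\sum_ja_j\big(l_j(x_0)-l_j(x)\big)\le C .
\]
If $l_j(x)\ge l_j(x_0)/2$, then $|a_j|\le C$, because $l_j$ is bounded on $P$. Each remaining
$a_j$ is bounded below and has a coefficient between $l_j(x_0)/2$ and $l_j(x_0)$ in this sum,
so it is bounded above as well. Thus $|\nabla F|\le C$ almost everywhere on $P$. \qed

\end{document}
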